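\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1: #2.}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rm}{Rm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Calder\'on problem for systems on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy data of a connection Laplacian with a potential, given on any non-empty open subset of the boundary, determine the connection and the potential up to gauge. The manifold is an arbitrary smooth compact connected Riemannian manifold with boundary, of dimension at least two. The bundle and its rank are arbitrary, the connection need not be unitary, the potential is any smooth endomorphism, and zero may be a Dirichlet eigenvalue. If the manifold, the metric and the bundle are unknown, the same data determine them as well, up to the natural invariances.
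\end{abstract}

\maketitle

\section{Introduction}

The Calder\'on problem for systems asks whether boundary measurements determine the matrix coefficients of an elliptic equation. Eskin \cite{Esk01} proved uniqueness in Euclidean domains, and Ceki\'c \cite{Cek23} on manifolds conformal to subdomains of $\R^2\times M_0$. Both proofs use complex geometric optics solutions, which require special geometry. A method that needs no such solutions was recently introduced in \cite{OAI26a}. It has been applied to unitary connections of rank two \cite{OAI26b} and to scalar equations \cite{CFKU26}, in dimension at least three. Here we develop it further and prove uniqueness for all smooth operators of Laplace type, in all dimensions $n\geq2$.

\subsection{Calder\'on problem for systems}
Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\geq 2$ with non-empty boundary, and let $E\to M$ be a complex vector bundle of rank $r\geq1$. Given a smooth connection $\nabla$ on $E$ and $Q\in C^\infty(M,\operatorname{End}E)$, set
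\[
 \mc L_{g,\nabla,Q}:=-\Tr_g\nabla^2+Q .
\]
For $E=M\times\C^r$ and $\nabla=d+A$, this is the operator $\mc L_{A,Q}$ of \cite{Cek23}. Let $\Gamma\subset\partial M$ be non-empty and open, and write $\nu$ for the outer unit normal and $dS_g$ for the boundary density. The \emph{local Cauchy data} are
\[
 \mc C^\Gamma(g,\nabla,Q):=\big\{(u|_\Gamma,\ \nabla_\nu u\,dS_g|_\Gamma)\ \big|\ u\in C^\infty(M,E),\ \mc L_{g,\nabla,Q}u=0,\ \supp(u|_{\partial M})\subset\Gamma\big\}.
\]
When $0$ is not a Dirichlet eigenvalue, this is the graph of the local Dirichlet-to-Neumann (DN) map.

\begin{theorem}\label{thm:fixed}
Let $M$, $g$, $E$, $\Gamma$ be as above, and assume $\mc C^\Gamma(g,\nabla_1,Q_1)=\mc C^\Gamma(g,\nabla_2,Q_2)$. Then there is a smooth automorphism $G$ of $E$, with $G|_\Gamma=\id$, such that
\[
 \nabla_2G=G\nabla_1,\qquad Q_2G=GQ_1 .
\]
If both connections are unitary for a given Hermitian metric, then $G$ is unitary.
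\end{theorem}

Theorem 1.1 of \cite{Cek23} is the case in which $\Gamma=\partial M$, $E$ is trivial, $0$ is not a Dirichlet eigenvalue, $n\geq3$, and $(M,g)$ is contained in $(\R^2\times M_0,c(e\oplus g_0))$. All of these assumptions are now removed.

\subsection{Unknown geometry}
If the metric is also unknown, there are two more invariances: diffeomorphisms and conformal changes. For $\omega\in C^\infty(M,\R)$ we have
\begin{equation}\label{eq:conf}
 e^{-\frac{n+2}2\omega}\mc L_{g,\nabla,Q}\,e^{\frac{n-2}2\omega}=\mc L_{e^{2\omega}g,\nabla,Q^\omega},\qquad
 Q^\omega:=e^{-2\omega}\big(Q-e^{-\frac{n-2}2\omega}\Delta_g(e^{\frac{n-2}2\omega})\id\big).
\end{equation}
Call $\omega$ \emph{admissible} if $n=2$, or if $n\geq3$ and $\omega=\partial_\nu\omega=0$ on $\Gamma$. An admissible change preserves the Cauchy data.

\begin{theorem}\label{thm:main}
For $j=1,2$, let $(M_j,g_j,E_j,\nabla_j,Q_j)$ be as above. Suppose that non-empty open subsets of $\partial M_1$ and $\partial M_2$ are smoothly identified and denoted by $\Gamma$, and that $E_1|_\Gamma$ is identified with $E_2|_\Gamma$. Then
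\begin{equation}\label{eq:data}
 \mc C^\Gamma(g_1,\nabla_1,Q_1)\subset\mc C^\Gamma(g_2,\nabla_2,Q_2)
\end{equation}
if and only if there are a diffeomorphism $\Psi:M_1\to M_2$ and a bundle isomorphism $G:E_1\to\Psi^*E_2$, both equal to the identity over $\Gamma$, and an admissible $\omega$, such that
\[
 \Psi^*g_2=e^{2\omega}g_1,\qquad (\Psi^*\nabla_2)G=G\nabla_1,\qquad (\Psi^*Q_2)G=GQ_1^\omega .
\]
\end{theorem}

If $n\geq3$ and $Q_1=Q_2=0$, then $e^{\frac{n-2}2\omega}$ is harmonic with Cauchy data $(1,0)$ on $\Gamma$, so $\Psi$ is an isometry.

\subsection{Previous work}
The closest results are three recent preprints, all for $n\geq3$ and data on an arbitrary boundary patch. The metric is determined from the Laplace--Beltrami operator in \cite{OAI26a}. The metric and a \emph{unitary} connection on the \emph{trivial bundle of rank two}, with \emph{no potential}, are determined in \cite{OAI26b}. C\^arstea--Feizmohammadi--Krupchyk--Uhlmann \cite[Theorem 1.1]{CFKU26} prove Theorem \ref{thm:main} for the \emph{trivial line bundle}. They also recover a bounded scalar potential for $n\geq2$ when the other coefficients are known.

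In arbitrary rank, uniqueness was known in the geometries of \cite{Esk01,Cek23}, for Yang--Mills connections \cite{Cek20}, and in the analytic category \cite{GK24}. On a fixed surface, Albin--Guillarmou--Tzou--Uhlmann \cite{AGTU13} recover a unitary connection and a matrix potential from full data. Local data in dimension two are treated in \cite{GT11,IUY10} for scalar equations and in \cite{IY12} for systems in planar domains. To our knowledge, Theorem \ref{thm:fixed} is new on general manifolds with $n\geq3$ for every $r\geq3$, and for $r=2$ as soon as there is a potential or the connection is not unitary. For $r\geq2$ it also appears to be new on general surfaces with local data.

\subsection{Proof ideas}
The framework is that of \cite{OAI26a,OAI26b}. Suppose that the two operators and their Green kernels agree on one side of a hypersurface. The kernels then glue to a \emph{mixed kernel}, which solves the first equation in $x$ and the transpose of the second in $y$. This kernel is continued up to a tube $|x-y|\sim R(x)$ around the diagonal. Its flux defines an operator $T$ that transfers solutions of the second equation to solutions of the first. A continuity argument lets $R$ tend to zero.

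From \cite{OAI26a} we take the mixed kernel, its continuation, the log-concave radii and the global scheme, which in turn builds on \cite{LU01,LLS20}. From \cite{OAI26b} we take the coordinates given by real traces of matrix solutions, and the use of the conformal Killing operator for the first moment of $T$. The multiplier estimate in Lemma \ref{lem:energy} is a version for systems of the main estimate of \cite{CFKU26}, which we also follow in the treatment of Dirichlet eigenvalues. Everything needed from these three preprints is proved below.

The new ingredient is the way in which the continuity argument is closed. The papers above combine a precise bound for $T$, or for the kernel, with identities for the first few moments. We need only the crude bound $\|T\|\lesssim R^{-2}$. It shows that $T$ agrees, up to a high power of $R$, with a \emph{fixed differential operator} $\id+B$ of large order. The homogeneous parts of $B$ then satisfy a triangular system of conformal Killing equations, with an error that is quadratic in $B$. We estimate its solution by the Pestov identity in a metric of negative curvature (Lemma \ref{lem:improve}). This nearly doubles the order of smallness of $B$. The argument needs no symmetry or commutativity of the coefficients. It also does not require the conformal Killing equation to be of finite type, and so it covers $n=2$.

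\subsection{Further remarks and perspectives}
The Dirichlet and Neumann data are given on the same set; for disjoint sets there are counterexamples \cite{DKN19}. We treat only smooth coefficients and prove no stability estimate. Our proof bypasses the complex parallel transport of \cite{Cek23}, and does not decide whether that transform is injective for $r\geq2$.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:kernel} we state a local uniqueness theorem and continue the mixed kernel to the complement of a thin cone. The local theorem is proved in Section \ref{sec:local}, and Theorems \ref{thm:fixed} and \ref{thm:main} in Section \ref{sec:global}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Operators of Laplace type}
A second order operator $P$ is of \emph{Laplace type} if its principal symbol is $|\xi|_g^2\id$ for some metric $g$. Every such operator equals $\mc L_{g,\nabla,Q}$ for a unique pair $(\nabla,Q)$, see \cite[Proposition 2.5]{BGV92}. The class is closed under transposition and under multiplication by positive functions.

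Call a real function $\alpha$ a \emph{Carleman weight} for $g$ if $d\alpha\neq0$ and $\Tr_\pi\nabla^2\alpha>0$ for each $2$-plane $\pi$ containing $\nabla\alpha$. This condition is open and conformally invariant. For such $\alpha$, for $u$ supported in a fixed compact set and for large $\tau$, we have \cite[Theorem 28.2.3]{Hor85}
\begin{equation}\label{eq:carleman}
 \tau^3\|e^{\tau\alpha}u\|_{L^2}^2+\tau\|e^{\tau\alpha}du\|_{L^2}^2\leq C\|e^{\tau\alpha}Pu\|_{L^2}^2 .
\end{equation}
Here the scalar estimate is applied to each component, and the matrix lower order terms are absorbed. In particular, $P$ has the unique continuation property (UCP) from open sets and from Cauchy data.

\subsection{Jets of solutions}\label{ssec:jets}
Fix local coordinates and a frame. The \emph{reduced $k$-jet} of $u$ consists of the $\partial^\alpha u$ with $|\alpha|\leq k$ and $\alpha_n\leq1$. A differential operator is \emph{reduced} if it involves only derivatives with $\alpha_n\le 1$. A \emph{formal solution} at $x$ is a smooth $w$ such that $Pw$ vanishes to infinite order at $x$.

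The equation can be solved for $\partial_n^2u$. Hence the reduced $k$-jet of a formal solution determines its $k$-jet, and by Borel's lemma it can be prescribed freely. For the same reason, each differential operator $F$ is uniquely of the form $F'P+F^\flat$ with $F^\flat$ reduced. The order of $F^\flat$ is at most that of $F$. Its coefficients depend linearly on those of $F$, and the top order symbols of $F$ and $F^\flat$ agree modulo $|\xi|_g^2$.

The next lemma is a standard duality argument, cf.\ \cite{LLS20,OAI26a}.

\begin{lemma}\label{lem:jets}
Assume that the Dirichlet problem for $P$ on $M$ is uniquely solvable. For $f\in C^\infty(M,E)$, let $u^f$ solve $Pu^f=f$, $u^f|_{\partial M}=0$. Let $O_0\subset M^\circ$ be open and non-empty, and let $Z\subset M$ be finite. If $w|_{\partial M}=0$ and $w$ is a formal solution at each point of $Z$, then for each $k$ there is $f\in C_c^\infty(O_0,E)$ such that $u^f$ and $w$ have the same $k$-jets on $Z$.
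\end{lemma}
\begin{proof}
Let $\ell$ be a linear functional on $k$-jets at $Z$ that annihilates these $u^f$, and put $v(h):=\ell(u^h)$. On $M^\circ\setminus Z$, $v$ is a distributional solution of $P^tv=0$ that vanishes on $O_0\setminus Z$. So it vanishes there by UCP. By local elliptic regularity, $|v(h)|\leq C\|h\|_{L^2}$ for $h$ vanishing on a fixed neighbourhood of $Z$. By density, $v(h)=0$ for all $h$ vanishing near $Z$, and then for all $h$ vanishing to infinite order on $Z$. Thus $\ell(w)=v(Pw)=0$, and finite-dimensional duality gives the claim.
\end{proof}

\subsection{Boundary determination}
In this subsection and the next, assume \eqref{eq:data} and write $P_j:=\mc L_{g_j,\nabla_j,Q_j}$. We use boundary normal coordinates $(z,t)$, and frames that agree on $\Gamma$ and are parallel along the normal geodesics.

\begin{proposition}\label{prop:bdry}
If $n\geq3$, then $g_1$ and $g_2$ induce the same first and second fundamental forms on $\Gamma$. For every $n\geq2$, after admissible conformal changes, the coefficients of $P_1$ and $P_2$ have the same Taylor series along some coordinate ball $\Gamma_0\subset\Gamma$.
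\end{proposition}
\begin{proof}
Drop the index, and write $g=dt^2+h_t$ and $\nabla=d+A$. The Dirichlet problem is solvable for boundary values in a subspace of finite codimension, and its kernel has finite dimension. For each solution, $\nabla_\nu u$ equals $\Lambda(u|_{\partial M})$ modulo a fixed finite-dimensional space of smooth sections, where $\Lambda$ is a classical pseudodifferential operator. Its symbol $\ell\sim|\xi|_h+\ell_0+\ell_{-1}+\dotsb$ is given by the usual factorisation \cite{LU89,Cek20}: it is the value at $t=0$ of the solution of
\[
 \ell\,\#\,\ell-\tfrac12\Tr_h(\partial_th)\,\ell-\partial_t\ell=\text{full symbol of }\mc L_{h_t,d+A_t,Q_t}.
\]
By induction on $i\geq1$, for $|\xi|_h=1$,
\begin{equation}\label{eq:symbol}
 2^{i-1}\ell_{1-i}=\tfrac14\big(\Tr_h\partial_t^ih-\partial_t^ih(\xi^\sharp,\xi^\sharp)\big)\id-\sqrt{-1}\,\partial_t^{i-1}A(\xi^\sharp)+\partial_t^{i-2}Q+\dotsb .
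\end{equation}
The term in $Q$ is absent for $i=1$. The omitted terms involve only lower normal derivatives of $h$, $A$, $Q$ than those displayed, together with their tangential derivatives.

By \eqref{eq:data}, $dS_{g_1}\Lambda_1-dS_{g_2}\Lambda_2$ has finite rank over $\Gamma$, so its symbol vanishes there.

Let $n\geq3$. The principal symbol $(\det h)^{1/2}|\xi|_h$ determines $h_0$. A symmetric tensor $\dot h$ with $\dot h=(\Tr_h\dot h)h$ is zero, so the even part of $\ell_0$ determines $\partial_th$. This proves the first claim. As in \cite{CFKU26}, choose by Borel's lemma an admissible $\omega$ for which $\re\Tr Q^\omega$ vanishes to infinite order on $\Gamma_0$; this is a formal Cauchy problem for $e^{\frac{n-2}2\omega}$. After this change, we argue inductively in \eqref{eq:symbol}. The odd part determines $\partial_t^{i-1}A$, the real trace of the even part determines $\partial_t^ih$, and the remainder determines $\partial_t^{i-2}Q$.

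If $n=2$, choose $\omega$ so that on $\Gamma_0$ the coordinate $z$ is arclength, the geodesic curvature is zero, and the Gaussian curvature vanishes to infinite order. Then $h_t=dz^2+O(t^\infty)$ for both metrics, and \eqref{eq:symbol} determines the jets of $A$ and $Q$.
\end{proof}

\subsection{Extensions}\label{ssec:ext}
Make the conformal changes of Proposition \ref{prop:bdry}. Take a small $b\in C_c^\infty(\Gamma_0)$ with $b\geq0$ and $\{b>0\}$ a ball. Attach $\{-b(z)\leq t\leq0\}$ to $M_j$ to obtain a compact manifold $\wM_j$, and set $O:=\{-b(z)<t<0\}$. Extend the bundles using the normal frames. Extend the coefficients of $P_1$ smoothly to $t<0$, and use the same extension for $P_2$. By Proposition \ref{prop:bdry}, both extended operators are smooth.

\begin{lemma}\label{lem:cap}
After adding to both operators the same potential with compact support in $O$, the Dirichlet problems on $\wM_1$ and $\wM_2$ are uniquely solvable. For $f\in C_c^\infty(O,\C^r)$, the solutions $u_1^f$ and $u_2^f$ then agree on $O$ and have the same Cauchy data on $\Gamma$.
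\end{lemma}
\begin{proof}
The Dirichlet realisation of $P_1$ has index zero. If it is not invertible, take non-zero $u$ and $v$ in its kernel and in the kernel of its transpose. By UCP, both are non-zero at some point of $O$. So there is a potential $V$ supported in $O$ with $\int\langle Vu,v\rangle\neq0$. By the Lyapunov--Schmidt reduction, $P_1+tV$ has a strictly smaller kernel for small $t\neq0$. Iterating, an arbitrarily small potential makes $P_1$ invertible. Invertibility is an open condition, so we can then do the same for $P_2$.

The Dirichlet data of $u_1^f|_{M_1}$ are supported in $\supp b$. By \eqref{eq:data}, some solution on $M_2$ has the same Cauchy data on $\Gamma$ and vanishes on $\partial M_2\setminus\supp b$. By the equations, it has the same Taylor series as $u_1^f$ along $\Gamma_0$. Gluing it to $u_1^f|_O$ gives a smooth solution of the Dirichlet problem on $\wM_2$ with source $f$, which must be $u_2^f$.
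\end{proof}

\subsection{Two consequences of negative curvature}
For a distance function $\sigma(x,y)$ and a vector $V=(V_x,V_y)$, let $V^\perp$ consist of the components of $V_x$ and $V_y$ orthogonal to the connecting geodesic.

\begin{lemma}\label{lem:convex}
Let $\sigma$ be the distance of a metric $h$, smooth near $z_0=(x_0,y_0)$ with $x_0\neq y_0$. Assume that the sectional curvature is at most $-\kappa<0$ along the connecting geodesic, and put $\kappa_0:=\frac14\min(\kappa\sigma,\sigma^{-1})$. Then at $z_0$
\[
 \nabla^2\sigma(V,V)\geq\kappa_0|V^\perp|^2,\qquad|\Delta_x\sigma-\Delta_y\sigma|\leq C_n\sigma^2\sup|\nabla\Rm|,
\]
where the supremum is over the geodesic. Moreover, there are Carleman weights $\alpha$ near $x_0$ and $\beta$ near $y_0$, vanishing at these points, such that
\[
 \alpha(x)+\beta(y)<\sigma(x,y)-\sigma(z_0)
\]
in a punctured neighbourhood of $z_0$. The function $\alpha$ is also a Carleman weight near $x_0$ for each metric $h_1$ with $|h_1-h|+|\nabla h_1|\leq c_n\min(1,\kappa_0)$ at $x_0$.
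\end{lemma}
\begin{proof}
By the second variation formula, $\nabla^2\sigma(V,V)\geq\int_0^\sigma(|J'|^2+\kappa|J|^2)$, where $J$ is the normal Jacobi field with end values $V^\perp$. At either end, $|J|^2\leq2\sigma^{-1}\int|J|^2+2\sigma\int|J'|^2$. This gives the first bound.

In a parallel frame $(e_i)$, $\Delta_y\sigma$ is the sum over $i$ of the minima of the index form among fields with end values $(0,e_i)$. The same holds for $\Delta_x\sigma$, with the curvature matrix $\mc R(t)$ replaced by $\mc R(\sigma-t)$. The minimisers have norm at most $1$, and $|\mc R(t)-\mc R(\sigma-t)|\leq C_n\sigma\sup|\nabla\Rm|$. This gives the second bound.

Finally, prescribe $d\alpha=d_x\sigma$ and $\nabla^2\alpha=\frac{\kappa_0}4(2h-3\,d\alpha^2)$ at $x_0$, and likewise for $\beta$. Then $\nabla^2(\sigma-\alpha-\beta)$ is positive definite at $z_0$. The trace of $\nabla^2\alpha$ on planes containing $\nabla\alpha$ is $\kappa_0/4$. Replacing $h$ by $h_1$ changes it by $O(\kappa_0|h_1-h|+|\nabla h_1|)$.
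\end{proof}

We identify trace-free symmetric contravariant $j$-tensors with harmonic polynomials of degree $j$ in $\xi\in T^*M$. Let $\mc X$ be the Hamiltonian vector field of $\frac12|\xi|_g^2$. The \emph{conformal Killing operator} $X_+\beta$ is the harmonic part of $\mc X\beta$, that is, its class modulo $|\xi|_g^2$.

\begin{lemma}\label{lem:pestov}
Suppose that the sectional curvatures of $e^{2\omega}g$ are at most $-e^{-2\omega}\varkappa$, for a function $\varkappa\geq0$. Then for $j\geq1$ and compactly supported trace-free $\beta$ of degree $j$,
\[
 \int\varkappa\,e^{(2j+n-2)\omega}|\beta|_g^2\,d\mathrm{vol}_g\leq C_{j,n}\int e^{(2j+n-2)\omega}|X_+\beta|_g^2\,d\mathrm{vol}_g .
\]
\end{lemma}
\begin{proof}
On the unit sphere bundle of any metric, the Pestov identity for spherical harmonics of degree $j$ reads \cite[Proposition 3.4]{PSU15}
\[
 (2j+n-3)\|X_-\beta\|^2+\|\nabla^{\mathrm h}\beta\|^2-(\mc R\nabla^{\mathrm v}\beta,\nabla^{\mathrm v}\beta)=(2j+n-1)\|X_+\beta\|^2 .
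\]
Here $X_-=\mc X-X_+$, $\nabla^{\mathrm h}$ and $\nabla^{\mathrm v}$ are the horizontal and vertical gradients, and $\mc R$ is the Jacobi operator. Apply this to $e^{2\omega}g$ and drop the first two terms. On each fibre, $\|\nabla^{\mathrm v}\beta\|^2=j(j+n-2)\|\beta\|^2$. The conformal change multiplies $X_+$ by $e^{-2\omega}$, the norm of a $j$-tensor by $e^{j\omega}$, and the volume by $e^{n\omega}$.
\end{proof}

\section{The mixed Green kernel}\label{sec:kernel}

Let $P_1,P_2$ be operators of Laplace type, with metrics $g_1,g_2$, acting on $\C^r$-valued functions on a neighbourhood $\Omega_0$ of $0\in\R^n$, $n\geq2$. Let $K_j$ be pseudodifferential operators of order $-2$ with $P_jK_j=K_jP_j=\id$ on $C_c^\infty(\Omega_0)$. Their kernels with respect to Lebesgue measure satisfy, locally,
\begin{equation}\label{eq:green}
 |\partial^\alpha K_j(x,y)|\leq C_\alpha|x-y|^{-n-|\alpha|}.
\end{equation}
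Let $\mc V$ be a vector space of \emph{pairs} $(u_1,u_2)$ with $P_ju_j=0$ on $\Omega_0$. Let $U\subset\Omega_0$ be an open set which, near $0$, contains one side of a smooth hypersurface through $0$. This section and the next are devoted to the following result.

\begin{theorem}\label{thm:local}
Assume that:
\begin{enumerate}
\item $P_1=P_2$ on $U$, $K_1=K_2$ on $U\times U$, and $u_1=u_2$ on $U$ for all pairs;
\item the components $u_2$ realise all finite jets at $0$ of formal solutions of $P_2$;
\item $(v,v)\in\mc V$ for every constant $v\in\C^r$, and there are $r\times r$ matrix functions $(Y_1^l,Y_2^l)$, $1\leq l\leq n$, with columns in $\mc V$, such that $\re\Tr Y_1^l=\re\Tr Y_2^l$ and these $n$ functions are coordinates near $0$.
\end{enumerate}
Then there is a neighbourhood of $0$ on which $u_1=u_2$ for all pairs.
\end{theorem}

\subsection{Normalisations}
Write $g:=g_2$ and $x=(x',x_n)$. Choose coordinates with $g(0)=e$ and $U\supset\{x_n<|x'|^2\}$ near $0$. Then replace $x_n$ by $(1-e^{-\Lambda x_n})/\Lambda$ with $\Lambda$ large. After shrinking $\Omega_0$ and $U$, we may assume that
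\begin{equation}\label{eq:normal}
 U=\Omega_0\cap\{x_n<\tfrac12|x'|^2\},\qquad -x_n\ \text{ is a Carleman weight for } g .
\end{equation}
Multiply $P_1$ by a positive function, equal to $1$ on $U$, so that $g_1^{nn}=g^{nn}$, and change $K_1$ accordingly. Then
\[
 W:=P_1-P_2
\]
is reduced, vanishes on $U$, and has a real scalar principal symbol. From now on, $F^\flat$ refers to reduction modulo $P_2$.

\subsection{Continuation across a hypersurface}
A \emph{joint solution} is a $\C^r\otimes\C^r$-valued function $K(x,y)$ with $P_1K=0$ and $P_2^tK=0$. Here $P_1$ acts on $x$ and the first factor, and $P_2^t$ acts on $y$ and the second factor. Since $P_1+P_2^t$ is of Laplace type, joint solutions are smooth and satisfy UCP. The following is a special case of the continuation results in \cite[Section 3]{OAI26a} and \cite[Section 3]{OAI26b}.

\begin{lemma}\label{lem:cross}
Let $\alpha$ and $\beta$ be Carleman weights for $g_1$ and $g_2$ that vanish at $x_0$ and $y_0$, respectively. A joint solution $K$, given near $(x_0,y_0)$ on $\{\alpha(x)+\beta(y)>0\}$, extends as a joint solution to a neighbourhood of $(x_0,y_0)$.
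\end{lemma}
\begin{proof}
For this proof, use coordinates centred at $x_0$ and $y_0$ with $\alpha=x_n$ and $\beta=y_n$.

\step1{an interpolation inequality} Fix small $\epsilon,\rho>0$ so that $\tilde\alpha:=x_n-\epsilon|x|^2$ is a Carleman weight for $|x|\leq3\rho$. For $0<s\ll\epsilon\rho^2$, put $d:=\epsilon s^2/4$ and
\[
 X:=\{|x|<3\rho,\ x_n>-s\},\quad X':=\{|x|<2\rho,\ x_n>s+d\},\quad X'':=\{|x|<\rho,\ \tilde\alpha>-d\}.
\]
Take $\chi\in C_c^\infty(\{|x|<2\rho,\ -s<x_n<s+2d\})$ equal to $1$ near $\{|x|\leq\rho,\ -s+d\leq x_n\leq s+d\}$. Then $\supp d\chi$ is covered by two compact sets. One lies in $X'$, and there $\tilde\alpha\leq s-2d$. The other lies in $X$, and there $\tilde\alpha\leq-s-2d$. Also, $\chi=1$ on $X''\setminus X'$.

If $P_1u=0$ on $X$, then \eqref{eq:carleman} for $\chi u$ and interior estimates give, in $L^2$ norms,
\[
 \|u\|_{X''}\leq C\big(e^{\tau(s-d)}\|u\|_{X'}+e^{-\tau(s+d)}\|u\|_X\big)
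\]
for large $\tau$. Optimising in $\tau$,
\[
 \|u\|_{X''}\leq C\|u\|_{X'}^\theta\|u\|_X^{1-\theta},\qquad\theta:=\frac{s+d}{2s}>\frac12 .
\]
With the same parameters, this holds for $P_2^t$ on the analogous sets $Y,Y',Y''$.

\step2{a series} The function $K$ is bounded on $(X\times Y')\cup(X'\times Y)$, since $x_n+y_n\geq d$ there. Consider the restriction to $L^2(X')$ of the Hilbert space of $L^2(X)$ solutions of $P_1u=0$. It is injective by UCP. It factors through every Sobolev space, so its singular values $s_i$ decay faster than any power of $i$. Let $(e_i)$ be an orthonormal basis that is orthogonal in $L^2(X')$, with $\|e_i\|_{X'}=s_i$. Set
\[
 h_i(y):=s_i^{-2}\int_{X'}\langle K(x,y),e_i(x)\rangle\,dx,\qquad y\in Y,
\]
with the pairing in the first factor. Then $P_2^th_i=0$ and $\|h_i\|_Y\leq C/s_i$.

On $X\times Y'$ we have $K=\sum e_i\otimes h_i$, so $\|h_i\|_{Y'}\leq C$. By Step 1, $\|e_i\|_{X''}\|h_i\|_{Y''}\leq Cs_i^{2\theta-1}$. Thus the series converges to a joint solution on $X''\times Y''$. It equals $K$ on the non-empty set $X''\times(Y''\cap Y')$. By UCP, it equals $K$ on the convex set $(X''\times Y'')\cap\{x_n+y_n>0\}$.
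\end{proof}

\subsection{The singular set}
Off the diagonal, define
\[
 K(x,y):=K_1(x,y)\ \text{ if }y\in U,\qquad K(x,y):=K_2(x,y)\ \text{ if }x\in U .
\]
By assumption (1), this is a well-defined joint solution. For a small $\delta_0$, let
\[
 \mc N:=\{(x,y)\mid x\neq y,\ \ |x'|,\,|y'|,\,|x_n\pm y_n|<\delta_0\},\qquad\vv:=\partial_{x_n}+\partial_{y_n}.
\]
Call an open subset of $\mc N$ \emph{descending} if it is preserved by motion in the direction $-\vv$ within $\mc N$. The set $\mc N\cap\{x\in U\text{ or }y\in U\}$ is descending and contains $\mc N\cap\{x_n+y_n<0\}$. By UCP, any two extensions of $K$ to larger descending sets agree on the overlap. So there is a largest descending set $\Omega$ to which $K$ extends as a joint solution. Put $S:=\mc N\setminus\Omega$. If $(x,y)\in S$, then $x,y\notin U$.

\begin{lemma}\label{lem:max}
Let $z_0=(x_0,y_0)\in S$ and $\phi=\alpha(x)+\beta(y)$, where $\alpha,\beta$ are Carleman weights for $g_1,g_2$. If $\vv\phi(z_0)<0$, then $\phi|_S$ has no local maximum at $z_0$.
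\end{lemma}
\begin{proof}
Otherwise $\{\phi>\phi(z_0)\}\subset\Omega$ near $z_0$. Lemma \ref{lem:cross} gives an extension $K'$ to a thin open cylinder $Z\ni z_0$, with axis along $\vv$ and bottom face in $\{\phi>\phi(z_0)\}$. Each point of $\Omega\cap Z$ is joined within $\Omega\cap Z$ to the bottom face, so $K'=K$ there by UCP. As $\Omega\cup Z$ is descending, this contradicts maximality.
\end{proof}

We deduce the following, cf.\ \cite[Lemma 3.1]{CFKU26}.

\begin{lemma}\label{lem:cone}
For every $\epsilon>0$, points $(x,y)\in S$ close to $(0,0)$ satisfy $|x-y|\leq\epsilon x_n$.
\end{lemma}
\begin{proof}
We rescale by maps $x\mapsto(x-(x_i',0))/\rho_i$, with $x_i'\to0$ and $\rho_i\to0$. The rescaled metrics converge to $e$, locally smoothly. The rescaled sets $S_i$ lie in $\{x_n,y_n\geq0\}$. So for large $i$, Lemma \ref{lem:max} applies to Euclidean Carleman weights on a fixed compact set avoiding the diagonal.

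\step1{a wide cone} We claim that $|x-y|\leq C\min(x_n,y_n)$ on $S$ near $(0,0)$. If not, by symmetry we may rescale so that points of $S_i$ converge to $(0,y^*)$ with $|y^*|=1$. Choose $y_0$ in the open lower half-space, with $y_0$ and $y^*-y_0$ linearly independent. Then choose an invertible matrix $A$ with $|A(y^*-y_0)|<|Ay_0|$. For large $p$, the functions
\[
 \alpha(x):=|x+e_n|^{-1},\qquad\beta(y):=|A(y-y_0)|^{-p}
\]
are Carleman weights on the closed upper half-space. They tend to $0$ at infinity, and $\alpha\leq1$ with equality only at $0$.

Take $\beta(0)<b<\beta(y^*)$. For small $t>0$, the set
\[
 \{(x,y)\mid x_n,y_n\geq0,\ \alpha(x)+t\beta(y)\geq1+tb\}
\]
forces $\beta(y)\geq b$ and $x$ close to $0$. It is therefore compact, it avoids the diagonal, and $\vv(\alpha+t\beta)<0$ on it. It meets $S_i$ for large $i$, so $\alpha+t\beta$ attains its maximum over $S_i$ there. This contradicts Lemma \ref{lem:max}.

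\step2{a thin cone} Let $\sigma$ be the distance of the hyperbolic metric $x_n^{-2}e$, so $\cosh\sigma=1+|x-y|^2/(2x_ny_n)$ and $\vv\sigma<0$. If $S$ does not accumulate at $(0,0)$, there is nothing to prove. Otherwise, let $\Lambda$ be the upper limit of $\sigma$ as $S\ni(x,y)\to(0,0)$. It is finite by Step 1, and we must show $\Lambda=0$.

If $\Lambda>0$, rescale so that points $z_i\in S_i$ converge to $z_0=(e_n,y^*)$ with $\sigma(z_0)=\Lambda$. Take $\alpha,\beta$ from Lemma \ref{lem:convex} and a small closed ball $Z$ about $z_0$. On $S_i\cap Z$ we have $\sigma\leq\Lambda+o(1)$. So $\alpha+\beta\leq-c<0$ on $S_i\cap\partial Z$ for large $i$, whereas $(\alpha+\beta)(z_i)\to0$. Hence $\alpha+\beta$ has a local maximum on $S_i$ inside $Z$, contradicting Lemma \ref{lem:max}.
\end{proof}

\section{Local uniqueness}\label{sec:local}

We now prove Theorem \ref{thm:local}. The parameters are fixed in the following order. First come a large integer $m$ and a small $\eta>0$, chosen in Lemma \ref{lem:energy}. These determine $\epsilon:=\eta/100$ and the integers in \eqref{eq:integers}. Next comes a small $\delta\leq\epsilon$, and last a small $a\leq\delta/4$. The parameter $s\in(0,\delta]$ varies. Constants $c,C$ are independent of all of these. Constants $C_*$ may depend on all of them \emph{except $a$ and $s$}.

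\subsection{A family of tubes}
Define $q=q_s(x_n)>0$ and $\lambda$ by
\[
 q+s\log(q/s)=x_n-a,\qquad\lambda:=(q+s)^{-1}.
\]
Then $0<q'<1$, and
\begin{gather}
 (\log q)'=\lambda,\qquad(\log q)''=-q\lambda^3,\qquad|(\log q)'''|\leq2\lambda^3,\label{eq:qder}\\
 \tfrac12(x_n-a)\leq q\leq\max(s,x_n-a),\qquad q\geq s/4\ \text{ if }\ x_n-a\geq-s.\label{eq:qbounds}
\end{gather}
Moreover, $q_s(x_n)\to0$ as $s\to0$ if $x_n<a$. Set
\begin{gather*}
 D:=\{|x'|<2\sqrt\delta,\ |x_n|<\delta\},\qquad R:=\epsilon q^2/\delta,\qquad\hat g:=R^{-2}g,\qquad\kappa:=R^2(\lambda+q\lambda^3),\\
 \mc T:=\{(x,y)\mid x\in\overline D,\ |x-y|<4\eta q(x)\}.
\end{gather*}
By \eqref{eq:normal}, $\overline D\setminus U$ avoids the sides and the bottom of $D$. Unless stated otherwise, $q,\lambda,R,\kappa$ are evaluated at $x$. On $\overline D$ we have
\begin{equation}\label{eq:sizes}
 q\leq\delta,\qquad\lambda\geq\frac1{2\delta},\qquad q^2\leq R\leq\epsilon q,\qquad R^2\leq\kappa,\qquad q^4\leq2\delta\kappa .
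\end{equation}
Let $\sigma$ be the distance and $\hat S$ the scalar curvature of $\hat g$.

\begin{lemma}\label{lem:geom}
Let $\eta$ and $\delta$ be small. For each $L\geq1$, the sectional curvatures of $q^{-2L}g$ on the $\delta$-neighbourhood of $D$ are at most $-cq^{2L}(\lambda+q\lambda^3)$. On $\mc T$, off the diagonal, $\sigma$ is smooth, $\vv\sigma<0$, and with respect to $\hat g$
\begin{gather}
 \frac{|x-y|}{2R}\leq\sigma\leq\frac{2|x-y|}R,\qquad\sigma R\lambda\leq1,\qquad\kappa\sigma^2\leq1,\label{eq:g1}\\
 \nabla^2\sigma(V,V)\geq c\kappa\sigma|V^\perp|^2,\qquad|\nabla^2\sigma|\leq C/\sigma,\qquad|\Delta_x\sigma-\Delta_y\sigma|\leq C\eta\kappa\sigma,\label{eq:g2}\\
 |\hat S(x)-\hat S(y)|\leq C\kappa,\qquad|\hat S(x)|+|\hat S(y)|\leq C\sigma^{-2}.\label{eq:g3}
\end{gather}
\end{lemma}
\begin{proof}
Put $\omega=-L\log q$. For a $2$-plane $\pi$, let $\vartheta$ be the squared $g$-norm of the component of $\nabla x_n$ orthogonal to $\pi$. By \eqref{eq:normal} and compactness, $\Tr_\pi\nabla^2(-x_n)\geq c-C\vartheta$. By the conformal change formula and \eqref{eq:qder},
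\begin{align*}
 -e^{2\omega}\sec_{e^{2\omega}g}(\pi)&=-\sec_g(\pi)+\Tr_\pi\nabla^2\omega+L^2\lambda^2\vartheta\\
 &\geq-C+L\lambda(c-C\vartheta)+Lq\lambda^3(|dx_n|^2-\vartheta)+L^2\lambda^2\vartheta .
\end{align*}
Since $\lambda$ is large and $q\lambda\leq1$, the right hand side is at least $c(\lambda+q\lambda^3)$.

On the Euclidean ball $\B(x,q/2)$, the functions $q$ and $\lambda$ vary by bounded factors. After dilating this ball to unit size, the metric $(R(x)/q(x))^2\hat g$ has uniform $C^3$ bounds and is close to $e$ near the centre. For small $\eta$, this gives the smoothness of $\sigma$ and the first bound in \eqref{eq:g1}. The other two follow from $\sigma R\leq8\eta q$.

Along the connecting geodesic $\gamma$, the curvature of $\hat g$ is at most $-c\kappa$, and
\[
 |\Rm|\leq CR^2\lambda^2\leq C\sigma^{-2},\qquad\sigma|\nabla\Rm|\leq C\sigma R^3\lambda^3\leq C\eta\kappa .
\]
Now \eqref{eq:g2} and \eqref{eq:g3} follow from Lemma \ref{lem:convex} and Hessian comparison. Finally, $\vv\sigma=\frac12\int_\gamma(\partial_n\hat g)(\dot\gamma,\dot\gamma)=\int_\gamma(-2\lambda+O(1))<0$.
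\end{proof}

Write $|W|$ for the size of the coefficients of $W$, and similarly for other operators. We will work under the condition
\begin{equation}\label{eq:Wsmall}
 |W|+|\partial W|\leq q^4\quad\text{on }D .
\end{equation}
It implies that $\hat g_1:=R^{-2}g_1$ satisfies $|\hat g_1-\hat g|+|\nabla\hat g_1|\leq Cq^4\leq C\delta\kappa$, with respect to $\hat g$.

By Lemma \ref{lem:cone}, there is $\delta_1>0$ such that $|x-y|\leq\epsilon x_n/100$ on $S\cap\{|x|,|y|<\delta_1\}$. Take $\delta$ so small that all points $(x,y)$ with $x\in\overline D$ and $|x-y|\leq2\delta$ lie in $\{|x|,|y|<\delta_1\}$ and, if $x\ne y$, in $\mc N$. Put $\Sigma:=S\cap\{x_n\leq\delta,\ |y|<\delta_1\}$. Then, for every $t>0$,
\begin{equation}\label{eq:far}
 \{x\in\overline D,\ x_n\geq t,\ \epsilon x_n/64\leq|x-y|\leq\delta\}\ \text{ is a compact subset of }\Omega,
\end{equation}
and this set does not depend on $a$ or $s$.

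\begin{lemma}\label{lem:shrink}
If \eqref{eq:Wsmall} holds for all parameters in $[s,\delta]$, then $\Sigma\subset\mc T\cap\{\sigma<1\}$ for the parameter $s$.
\end{lemma}
\begin{proof}
Let $(x,y)\in\Sigma$. If the parameter equals $\delta$, or if $x_n=\delta$, then $q\geq\delta/4$ by \eqref{eq:qbounds}. In these cases $|x-y|\leq R/6$ and $\sigma\leq1/3$.

The union of $\Sigma$ with the diagonal over $\overline D$ is compact. So if the claim fails, there is a largest parameter at which it fails. For that parameter, $\sigma\leq1$ on $\Sigma$, with equality at a point with $x_n<\delta$. This point is a local maximum of $\sigma|_S$. Apply Lemma \ref{lem:convex} there, with $\kappa_0\geq c\kappa$. For small $\delta$, the resulting $\alpha$ and $\beta$ are Carleman weights for $\hat g_1$ and $\hat g$, hence for $g_1$ and $g_2$. Since $\vv(\alpha+\beta)=\vv\sigma<0$ at that point, this contradicts Lemma \ref{lem:max}.
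\end{proof}

\subsection{An energy estimate}
In this subsection, norms, derivatives and integrals are taken with respect to $\hat g\oplus\hat g$. For $P=P_1$ or $P=P_2^t$, put $\hat P:=R^{\frac{n+2}2}PR^{-\frac{n-2}2}$, with $R$ evaluated at the variable on which $P$ acts. Write $|w|_1^2:=|dw|^2+\sigma^{-2}|w|^2$. The multipliers in the next proof are those of \cite{CFKU26}.

\begin{lemma}\label{lem:energy}
There are $m$ and $\eta$ such that the following holds for all small $\delta$. Assume \eqref{eq:Wsmall}. Let $w$ be smooth and compactly supported in $\mc T\cap\{x\in D,\ \sigma\geq1\}$, with no condition imposed at $\sigma=1$. Set $f:=|\hat P_1w|+|\hat P_2^tw|$. Then
\[
 I(w):=\int_{\sigma\geq1}\kappa\sigma^{m+1}|w|_1^2\leq C\int_{\sigma\geq1}\sigma^{m+1}f^2 .
\]
\end{lemma}
\begin{proof}
\step1{the difference of the equations} Let $c_n=\frac{n-2}{4(n-1)}$. By the conformal covariance of $-\Delta_g+c_n\mathrm{Scal}_g$,
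\begin{align*}
 \hat P_1w&=-\dv_x(\hat g_1^{-1}d_xw)+c_n\hat S(x)w+O(R|w|_1),\\
 \hat P_2^tw&=-\Delta_yw+c_n\hat S(y)w+O(R|w|_1).
\end{align*}
Indeed, the matrix lower order terms contribute $O(R|dw|+R^2\lambda|w|)$. Conjugating the second order part of $W$ leaves a further $O(q^4R^2\lambda^2|w|)$. Both are $O(R|w|_1)$, because $\sigma R\lambda\leq1$.

Put $\mu:=|d_x\sigma|_{\hat g_1}^{-2}$, and define
\[
 \Pi:=\mu\hat g_1^{-1}\oplus(-\hat g^{-1}),\qquad\Box w:=\dv(\Pi\,dw).
\]
Then $\Pi(d\sigma,d\sigma)=0$. Also, $\Pi$ differs from the parallel tensor $\hat g^{-1}\oplus(-\hat g^{-1})$ by $O(q^4)$, and $|\nabla\Pi|\leq Cq^4\leq C\eta\kappa$. By \eqref{eq:sizes}--\eqref{eq:g3},
\begin{equation}\label{eq:box}
 |\Box w|\leq C(f+\sqrt\kappa\,|w|_1),\qquad|\Delta_yw|\leq f+C\sigma^{-1}|w|_1,\qquad|\Box\sigma|\leq C\eta\kappa\sigma .
\end{equation}
The identities below are applied to each real component of $w$ and then summed.

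\step2{a tangential multiplier} Let $X:=\Pi\,d\sigma$, $V:=\Pi\,dw$ and $J:=2(Xw)V-\Pi(dw,dw)X$. Then $d\sigma(J)=2|Xw|^2$ and
\[
 \dv J=2(Xw)\Box w+2\nabla^2\sigma(V,V)-(\Box\sigma)\Pi(dw,dw)+O(|\nabla\Pi||dw|^2).
\]
Integrate $\dv(\sigma^mJ)$ over $\{\sigma\geq1\}$. The boundary term is non-positive, since $d\sigma(J)\geq0$. Use \eqref{eq:g2}, \eqref{eq:box} and
\[
 2\sigma^m|Xw||\Box w|\leq m\sigma^{m-1}|Xw|^2+m^{-1}\sigma^{m+1}|\Box w|^2 .
\]
As $\sigma^{m-1}\geq\kappa\sigma^{m+1}$, we obtain
\begin{equation}\label{eq:tang}
 \int\kappa\sigma^{m+1}\big(|Xw|^2+|V^\perp|^2\big)\leq C(m^{-1}+\eta)I(w)+C\int\sigma^{m+1}f^2 .
\end{equation}

\step3{the radial derivative} Fix $x$ and let $Y:=\nabla_y\sigma$. We have
\[
 \dv_y\big(2(Yw)\nabla_yw-|\nabla_yw|^2Y\big)=2(Yw)\Delta_yw+O(\sigma^{-1}|\nabla_yw|^2).
\]
Multiply by $\sigma^{m+2}-1$, which vanishes on the inner boundary, and integrate in $y$. With \eqref{eq:box}, this gives
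\[
 (m+2)\int\sigma^{m+1}\big(|Yw|^2-|V_y^\perp|^2\big)\leq C\int\sigma^{m+1}|w|_1^2+\int\sigma^{m+3}f^2 .
\]
Integrating $\dv_y(\sigma^m|w|^2Y)$ and using $\Delta_y\sigma\geq0$ gives the Hardy inequality
\[
 \int\sigma^{m-1}|w|^2\leq4m^{-2}\int\sigma^{m+1}|Yw|^2 .
\]
Multiply both inequalities by $\kappa(x)$ and integrate in $x$. Pointwise, $|dw|^2\leq C(|Xw|^2+|V^\perp|^2+|Yw|^2)$. Together with \eqref{eq:tang} and $\kappa\sigma^2\leq1$, this yields
\[
 I(w)\leq C(m^{-1}+\eta)I(w)+C\int\sigma^{m+1}f^2 .
\]
Choose $m$ large and $\eta$ small.
\end{proof}

\subsection{The transfer operator}
We return to Euclidean norms, and fix
\begin{equation}\label{eq:integers}
 p:=m+1+4n,\qquad k_0:=p+n+3,\qquad N:=2k_0,\qquad k:=N+1 .
\end{equation}
By assumption (2), there are finitely many \emph{basic pairs} whose second components have reduced $k$-jets forming a basis at $0$, and hence near $0$. Let $B$ be the unique reduced operator of order at most $k$ such that
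\[
 u_1=u_2+Bu_2\quad\text{for all basic pairs.}
\]
Its coefficients are smooth, vanish on $U$, and do not depend on $\delta$, $a$ or $s$. Our bootstrap hypothesis is
\begin{equation}\label{eq:boot}
 |B|\leq q_{s'}^N\ \text{ on }D\ \text{ for all }s'\in[s,\delta].
\end{equation}

We will use the following \emph{interpolation principle}. Let $\phi$ be a fixed smooth function near $0$ that vanishes on $U$. If $\|q^{-\gamma}\phi\|_{L^2(D)}\leq C_1$ with $\gamma>0$, then
\begin{equation}\label{eq:interp}
 |\partial^\alpha\phi|\leq C(\phi,\alpha,\gamma,\gamma',C_1)\,q^{\gamma'}\ \text{ on }D,\quad\text{for all }\alpha\text{ and all }\gamma'<\gamma .
\end{equation}
To see this, extend $\phi$ by zero to $\{x_n\leq\delta\}$. Since $q$ is increasing, $\|\phi\|_{L^2(x_n\leq t)}\leq C_1q(t)^\gamma$. Now interpolate on the half-space $\{x_n\leq t\}$ between this norm and a high Sobolev norm of $\phi$.

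For basic pairs, $Wu_2=-P_1Bu_2$, and $W$ is reduced. So the coefficients of $W$ are fixed linear combinations of derivatives of those of $B$. Thus \eqref{eq:boot} implies
\begin{equation}\label{eq:BW}
 |\partial^\alpha B|+|\partial^\alpha W|\leq C_{\alpha,N}\,q^{N-1},
\end{equation}
with constants independent of $\delta$, $a$ and $s$. For small $\delta$, this gives \eqref{eq:Wsmall}. By Lemma \ref{lem:shrink}, $K$ is then defined on $\mc T\cap\{\sigma\geq1\}$, and also for $x\in D$, $2R\leq|x-y|\leq\delta$.

For $x\in D$ and a solution of $P_2u=0$ on $\B(x,7R)$, define
\[
 Tu(x):=\int K(x,y)\,[P_2,\psi]u(y)\,dy,
\]
where $\psi\in C_c^\infty(\B(x,7R))$ equals $1$ near $\overline\B(x,2R)$. Since $P_2^tK=0$, the value does not depend on $\psi$. Locally in $x$ we may keep $\psi$ fixed, so $P_1Tu=0$. For $x\in U$ we have $K=K_2$ and hence $Tu(x)=u(x)$. By UCP,
\begin{gather}
 Tu_2=u_1\ \text{ on }D,\quad\text{for all pairs},\label{eq:Tpairs}\\
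 K(x,y)=T\big(K_2(\cdot,y)\big)(x),\qquad x\in D,\ 10R<|x-y|<\delta .\label{eq:TK}
\end{gather}
For \eqref{eq:TK}, note that both sides are joint solutions. As $R$ increases with $x_n$, each point of the indicated set moves within it, in the direction $-\vv$, into $\{x\in U\}$.

\begin{proposition}\label{prop:T}
There are $a_0>0$ and $C_*$ such that, if $s\leq a\leq a_0$ and \eqref{eq:boot} holds, then
\[
 |Tu(x)|\leq C_*R^{-2}\sup_{\B(x,7R)}|u|\qquad\text{for }x\in D,\ x_n\leq\delta/3 .
\]
\end{proposition}
\begin{proof}
Put $H:=K-K_2$. It vanishes for $x\in U$, and it satisfies $P_1H=-WK_2$ and $P_2^tH=0$. Let $\chi(t)$ be a cutoff equal to $1$ for $t\leq\delta/2$ and to $0$ for $t\geq3\delta/4$. Let $\zeta(t)$ be a cutoff equal to $1$ for $t\leq1$ and to $0$ for $t\geq2$. We apply Lemma \ref{lem:energy} to
\[
 w:=\chi(x_n)\,\zeta\Big(\frac{|x-y|}{\eta q(x)}\Big)\big(R(x)R(y)\big)^{\frac{n-2}2}H .
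\]
The number $I:=I(w)$ is finite. Since $\sigma\leq q^{-1}$, and the volume of $\hat g\oplus\hat g$ is at most $Cq^{-4n}dx\,dy$,
\begin{equation}\label{eq:Isup}
 I\leq C_*\sup\,q^{-p}f^2 .
\end{equation}

\step1{the energy controls $T$} Let $x_n\leq\delta/3$ and $4R\leq|x-y|\leq6R$. On the ball of radius $R/10$ about $(x,y)$, we have $\sigma\geq1$ and both cutoffs equal $1$. As $\kappa\geq R^2$, the Euclidean $L^2$ norm of $H$ on this ball is at most $C_*R\sqrt I$. That of $K_2$ is bounded, by \eqref{eq:green}. The interior estimate for $(P_1+P_2^t)K=0$ gives $|K(x,y)|\leq C_*R^{-n}(1+\sqrt I)$. Taking $d\psi$ supported in this annulus, we get
\begin{equation}\label{eq:TI}
 |Tu(x)|\leq C_*(1+\sqrt I)R^{-2}\sup_{\B(x,7R)}|u| .
\end{equation}
It remains to bound $I$.

\step2{the outer annulus} Let $x_n\leq\delta/3$ and $\eta q/2\leq|x-y|\leq3\eta q$. Let $u$ be a column of $K_2(\cdot,y)$. By \eqref{eq:green}, there is a combination $(u_1,u_2)$ of basic pairs, with coefficients at most $C_*q^{-n-k_0}$, such that $u_2$ and $u$ have the same $k_0$-jet at $x$. By Taylor's formula,
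\[
 |u-u_2|\leq C_*q^{-n-k_0-1}R^{k_0+1}\leq C_*q^{k_0+1-n}\quad\text{on }\B(x,7R).
\]
By \eqref{eq:Tpairs} and \eqref{eq:TK}, the corresponding column of $H(x,y)$ equals $Bu_2(x)+T(u-u_2)(x)$. Using \eqref{eq:boot}, \eqref{eq:TI} and $R\geq q^2$,
\[
 |H(x,y)|\leq C_*q^{N-n-k_0}+C_*(1+\sqrt I)q^{k_0-n-3}\leq C_*(1+\sqrt I)q^p .
\]
Now use the interior estimate for $(P_1+P_2^t)H=-WK_2$ on balls of radius $\eta q/10$, together with \eqref{eq:BW}. It gives
\begin{equation}\label{eq:outer}
 |H|+q|\partial H|\leq C_*(1+\sqrt I)q^p\qquad\text{for }x_n\leq\delta/4,\ \eta q\leq|x-y|\leq2\eta q .
\end{equation}

\step3{absorption} We estimate $f$ on the support of $w$, where $|x-y|\geq R/2$.

If $x_n\geq\delta/2$, then $q\geq x_n/4$ and $|x-y|\geq\epsilon x_n/64$. By \eqref{eq:far}, $q^{-p}f^2\leq C_*$ there.

Let $x_n\leq\delta/2$. By \eqref{eq:green} and \eqref{eq:BW}, the source $WK_2$ contributes at most $C_*q^{N-1}R^{-2}\leq C_*q^p$ to $f$. The cutoff $\zeta$ contributes at most $C_*(|H|+q|\partial H|)$, and only where $\eta q\leq|x-y|\leq2\eta q$. Let $q_*\leq\delta/16$, and suppose $a\leq q_*/2$. Where $q\leq q_*$, we have $x_n\leq\delta/4$ by \eqref{eq:qbounds}, so \eqref{eq:outer} applies. Where $q\geq q_*$, \eqref{eq:qbounds} and $s\leq a$ give $x_n\geq q_*$ and $q\geq x_n/4$, so \eqref{eq:far} applies with $t=q_*$.

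Thus \eqref{eq:Isup} yields
\[
 I\leq C_*q_*^p\,I+C_*'(q_*),
\]
where the first constant is independent of $q_*$, and neither depends on $a$ or $s$. Fix $q_*$ with $C_*q_*^p\leq1/2$, and set $a_0:=q_*/2$.
\end{proof}

\subsection{The triangular system}
The crude bound just obtained is enough to improve \eqref{eq:boot}.

\begin{lemma}\label{lem:improve}
Let $\delta$ be small. Under the assumptions of Proposition \ref{prop:T}, $|B|\leq C_*q^{N+1}$ on $D$.
\end{lemma}
\begin{proof}
Call a smooth function \emph{negligible} if each of its derivatives is bounded on $D$ by $C_*q^\gamma$, for every $\gamma<2N-2$. The constant may depend on $\gamma$ and on the derivative. Call an operator negligible if its coefficients are. We show that $B$ is negligible. All such bounds are trivial for $x_n\geq\delta/3$, where $q\geq\delta/24$.

\step1{an approximate intertwining relation} Let $(u_1,u_2)$ be \emph{any} pair, and let $x\in D$ with $x_n\leq\delta/3$. Let $(\tilde u_1,\tilde u_2)$ be the combination of basic pairs for which $\tilde u_2$ and $u_2$ have the same $k$-jet at $x$. Then $\tilde u_1(x)=(u_2+Bu_2)(x)$. By \eqref{eq:Tpairs} and Proposition \ref{prop:T},
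\[
 |(u_1-u_2-Bu_2)(x)|=|T(u_2-\tilde u_2)(x)|\leq C_*R^{k-1}\leq C_*q^{2N},
\]
with a constant depending on the pair. By \eqref{eq:interp},
\begin{equation}\label{eq:negl}
 u_1-u_2-Bu_2\ \text{ is negligible.}
\end{equation}
Apply $P_1=P_2+W$ to this function. We find that $(W+[P_2,B]+WB)u_2$ is negligible. The operator $WB$ is negligible by \eqref{eq:BW}. Now use finitely many pairs whose second components span the reduced $(k+2)$-jets near $0$. It follows that
\begin{equation}\label{eq:system}
 W+[P_2,B]^\flat\ \text{ is negligible.}
\end{equation}

Let $b_j(x,\xi)$ be the part of degree $j$ of the symbol of $B$, with $\xi$ standing for $\partial$. Let $\beta_j$ be its harmonic part. Reduced polynomials and harmonic polynomials are both complements to the multiples of $|\xi|_g^2$, so $b_j$ and $\beta_j$ determine each other by a smooth linear isomorphism. Write $P_2=-g^{il}\partial_i\partial_l+Z^i\partial_i+Z_0$. The commutator $[P_2,b_j(x,\partial)]$ has order at most $j+1$, and its symbol of that degree is $-2\mc Xb_j+[Z\cdot\xi,b_j]$.

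Suppose that $b_i$ is negligible for all $i>j$. Then the harmonic part of degree $j+1$ in \eqref{eq:system} reads
\begin{equation}\label{eq:killing}
 2X_+\beta_j=W_{j+1}+O(|\beta_j|)+\text{negligible},
\end{equation}
where $W_{j+1}$ is the harmonic part of degree $j+1$ of the symbol of $W$. The constant in $O(|\beta_j|)$ depends only on $P_2$ and $k$.

\step2{a weighted estimate} Let $1\leq j\leq k$. Let $\beta$ be a fixed trace-free tensor of degree $j$ that vanishes on $U$. Suppose that
\[
 |X_+\beta|\leq C_k|\beta|+C_*q^\gamma\qquad\text{for every }\gamma<2N-2,
\]
where $C_k$ is independent of $\delta$, $a$ and $s$. We claim that $\beta$ is negligible.

Take $N+n\leq\gamma<2N-2$, so that $L:=2\gamma/(2j+n-2)\geq1$. Apply Lemma \ref{lem:pestov} with $e^\omega=q^{-L}$ and $\varkappa=c\lambda$, as Lemma \ref{lem:geom} allows. We apply it to the components of $\chi(x_n)\beta$, which has compact support in $D$. Since $q\geq\delta/8$ on $\supp d\chi$, we get
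\[
 \int\lambda q^{-2\gamma}|\chi\beta|^2\leq C_k'\int q^{-2\gamma}|\chi\beta|^2+C_* .
\]
As $\lambda\geq1/(2\delta)$, the first term on the right is absorbed when $\delta$ is small. So $\|q^{-\gamma}\beta\|_{L^2(D)}\leq C_*$, and \eqref{eq:interp} proves the claim.

\step3{descending induction} For $j\geq2$ we have $W_{j+1}=0$. By \eqref{eq:killing} and Step 2, the symbols $b_k,b_{k-1},\dots,b_2$ are negligible, in turn. Applying \eqref{eq:negl} to the constant pairs shows that $b_0$ is negligible.

For $b_1=b_1^i\xi_i$ we argue as in \cite{OAI26b}. Write $b_1=\beta'\id+\beta''$, where $\beta'$ is a real vector field and $\re\Tr\beta''=0$. Apply \eqref{eq:negl} to $(Y_1^l,Y_2^l)$ and take the real trace. By assumption (3), $\re\Tr(b_1^i\partial_iY_2^l)$ is negligible for each $l$. The matrix $(\partial_i\re\Tr Y_2^l)$ is invertible, so
\begin{equation}\label{eq:trace}
 |\beta'|\leq C|\beta''|+C_*q^\gamma\qquad\text{for every }\gamma<2N-2 .
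\end{equation}
Now take $j=1$ in \eqref{eq:killing}, and project onto $\{\re\Tr=0\}$ along $\R\id$. This projection commutes with $X_+$, and it removes the real scalar term $W_2$. With \eqref{eq:trace}, we get $|X_+\beta''|\leq C_k|\beta''|+C_*q^\gamma$. By Step 2, $\beta''$ is negligible. By \eqref{eq:trace} and \eqref{eq:interp}, so is $\beta'$. Since $N+1<2N-2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The coefficients of $B$ vanish for $x_n<0$, so $|B|\leq C_Nx_n^{N+1}$ for $x_n\geq0$. If $x_n\geq2a$, or if $s\geq a$ and $x_n\geq0$, then $q\geq x_n/8$ by \eqref{eq:qbounds}. So for small $\delta$ we have $|B|\leq\frac12q^N$ in both cases. Fix such a $\delta$, small enough also for the preceding results. Then fix $a\leq\min(a_0,1/(2C_*))$, where $C_*$ is the constant of Lemma \ref{lem:improve}.

The set of $s\in(0,\delta]$ satisfying \eqref{eq:boot} is a relatively closed interval containing $[a,\delta]$. Let $s\leq a$ belong to it. For $x_n\leq2a$ we have $q\leq a$, and Lemma \ref{lem:improve} gives $|B|\leq\frac12q^N$. So this bound holds on all of $\overline D$. As $q_s$ is positive and continuous in $s$, \eqref{eq:boot} persists for slightly smaller $s$. Hence it holds for all $s>0$.

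Letting $s\to0$ gives $B=0$ on $D\cap\{x_n<a\}$. So $W=0$ on this connected neighbourhood of $0$. By UCP, $u_1=u_2$ there for every pair.
\end{proof}

\section{Global uniqueness}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The ``if'' part follows from \eqref{eq:conf}. For the converse, we may make the admissible changes of Proposition \ref{prop:bdry} and pass to the extensions of \S\ref{ssec:ext}. Fix a ball $O_0\Subset O$. All sources $f$ below are supported in $O_0$, and we allow matrix sources, acting column by column. Let $K_j$ be the Dirichlet inverse of $P_j$ on $\wM_j$. In the interior it is a pseudodifferential operator of order $-2$.

\step1{the maximal identification} Let $\rho_j$ be a boundary defining function of $\wM_j$. For $x\in\wM_j$, define
\[
 e_j(x):C_c^\infty(O_0,\C^r)\to(E_j)_x,\qquad e_j(x)f:=(u_j^f/\rho_j)(x).
\]
By Lemma \ref{lem:jets}, $e_j(x)$ is onto, and the maps at two distinct points are jointly onto. This includes boundary points. In particular, $\ker e_j(x)$ determines $x$.

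An \emph{identification} over an open set $U_1\subset\wM_1^\circ$ consists of a local diffeomorphism $\Psi:U_1\to\wM_2^\circ$ and a smooth isomorphism $F:E_1|_{U_1}\to\Psi^*E_2$ such that
\[
 u_2^f\circ\Psi=Fu_1^f\qquad\text{for all }f .
\]
By the preceding paragraph, identifications are injective and agree on overlaps. By Lemma \ref{lem:cap}, the identity is one over $O$. Let $U_1$ be the largest connected open set containing $O$ that carries an identification $(\Psi,F)$.

Use $(\Psi,F)$ to regard $P_2$ as an operator on $U_1$. Locally, there is a positive function $c$ for which $P_2-cP_1$ is reduced. Away from $\overline{O}_0$, this operator annihilates all $u_1^f$, so it vanishes by Lemma \ref{lem:jets}. Hence
\begin{equation}\label{eq:prop}
 P_2=cP_1\ \text{ on }U_1,\qquad c>0,\quad c|_O=1 .
\end{equation}
In particular, $\Psi$ is conformal. For $x\in U_1$, consider the distribution $\varphi\mapsto(K_2(c\varphi)-K_1\varphi)(x)$ on $U_1$. It is annihilated by $P_1^t$ and vanishes on $O_0$. By UCP,
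\begin{equation}\label{eq:kernels}
 K_2\,c=K_1\ \text{ on }U_1\times U_1 .
\end{equation}

\step2{limit points} Let $(p_1,p_2)\in\wM_1\times\wM_2$ lie in the closure of the graph of $\Psi$. Choose a matrix source $f_0$ such that $e_j(p_j)f_0$ is invertible for both $j$. This is possible because each condition is the non-vanishing of a non-zero polynomial; we use this remark again below. The functions
\[
 w_j^f:=(u_j^{f_0})^{-1}u_j^f
\]
are smooth near $p_j$, up to the boundary. They satisfy $w_2^f\circ\Psi=w_1^f$ near $(p_1,p_2)$. In the limit, $\ker e_1(p_1)=\ker e_2(p_2)$, so each of the two points determines the other. By compactness, $\Psi$ extends to a homeomorphism $\overline{U_1}\to\overline{\Psi(U_1)}$.

For matrix sources, put $t_j^f:=\re\Tr w_j^f$. If $p_j$ is an interior point, the $dt_j^f(p_j)$ span the cotangent space, by Lemma \ref{lem:jets}. If $p_j$ is a boundary point, they span exactly the annihilator of the normal. Indeed, their tangential parts are arbitrary by Lemma \ref{lem:jets}. On the other hand, the equation $P_j(u_j^{f_0}w_j^f)=0$ restricts on the boundary to $(\nabla_\nu u_j^{f_0})\,\partial_\nu w_j^f=0$, so $\partial_\nu w_j^f=0$.

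We claim that $p_1$ and $p_2$ are both interior or both on the boundary. Suppose that only $p_1$ is interior; the other case is symmetric. Choose $n$ sources such that $t_1:=(t_1^{f_1},\dots,t_1^{f_n})$ is a chart at $p_1$, and define $t_2$ with the same sources. Near $p_2$, the map $\Xi:=t_1^{-1}\circ t_2$ is smooth and extends $\Psi^{-1}$. As a limit of conformal linear maps, $d\Xi(p_2)$ is zero or invertible. By continuity, $dt_2^f(p_2)=dt_1^f(p_1)\,d\Xi(p_2)$ for all $f$. So these covectors span a space of dimension $0$ or $n$. But that dimension is $n-1$, a contradiction.

\step3{the identification is global} Suppose $U_1\neq\wM_1^\circ$. Then some coordinate ball in $U_1$ has a point $p_1\in\wM_1^\circ\setminus U_1$ on its boundary. By Step 2, $p_2:=\Psi(p_1)$ is interior, and neither point lies in $O$. Choose $f_1,\dots,f_n$ so that $t_j:=(t_j^{f_1},\dots,t_j^{f_n})$ is a chart at $p_j$ for both $j$, and use $u_j^{f_0}$ as frames. In these charts and frames, $\Psi$ and $F$ are the identity on $U_1$ near $p_1$.

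Extend $c$ smoothly by $c:=g_2^{nn}/g_1^{nn}$, and translate $t_1(p_1)=t_2(p_2)$ to $0$. We apply Theorem \ref{thm:local} to the operators $P_1$ and $c^{-1}P_2$, their inverses $K_1$ and $K_2c$, and the pairs $(w_1^f,w_2^f)$. Assumption (1) follows from \eqref{eq:prop} and \eqref{eq:kernels}. Assumption (2) follows from Lemma \ref{lem:jets}. Assumption (3) holds with the sources $f_0v$ and with $Y_j^l=w_j^{f_l}$. So $w_1^f=w_2^f$ on a fixed neighbourhood, and the identification extends past $p_1$. This contradicts maximality.

Hence $U_1=\wM_1^\circ$. By Step 2, $\Psi(\wM_1^\circ)$ is open and closed in $\wM_2^\circ$. So $\Psi:\wM_1\to\wM_2$ is a homeomorphism.

\step4{smoothness at the boundary} Let $p_1\in\partial\wM_1$ and $p_2=\Psi(p_1)$. Choose $f_1,\dots,f_{n-1}$ so that the $dt_j^{f_l}(p_j)$ are independent for both $j$. The metrics $|dt_j^{f_1}|_{g_j}^2\,g_j$ are smooth near $p_j$, up to the boundary. Since $\Psi$ is conformal and preserves $t^{f_1}$, it is an isometry between them in the interior. It therefore preserves their distances $d_j$ to the boundary.

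In the smooth charts $(t_j^{f_1},\dots,t_j^{f_{n-1}},d_j)$, the map $\Psi$ is the identity. Moreover,
\[
 F=\big((u_2^{f_0}/d_2)\circ\Psi\big)\,(u_1^{f_0}/d_1)^{-1}
\]
is smooth and invertible up to the boundary.

\step5{conclusion} As $\Psi$ is the identity on $O$, it restricts to a diffeomorphism $M_1\to M_2$. Write $\Psi^*g_2=e^{2\omega}g_1$, so that $c=e^{-2\omega}$, and set $G:=e^{\frac{n-2}2\omega}F$. By \eqref{eq:prop} and \eqref{eq:conf},
\[
 G^{-1}(\Psi^*P_2)G=\mc L_{e^{2\omega}g_1,\nabla_1,Q_1^\omega}.
\]
An operator of Laplace type determines its connection and potential, so the three identities in the theorem hold.

It remains to check the conditions on $\Gamma$. Let $x\in\Gamma$. If $x\in\overline O$, then $\Psi(x)=x$ and $F(x)=\id$ by continuity. Otherwise, $x$ lies on $\partial\wM_j$, and Lemma \ref{lem:cap} gives
\begin{equation}\label{eq:neumann}
 (\nabla_1)_\nu u_1^f\,dS_{g_1}=(\nabla_2)_\nu u_2^f\,dS_{g_2}\quad\text{at }x .
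\end{equation}
So $\ker e_1(x)=\ker e_2(x)$, and again $\Psi(x)=x$. If $n\geq3$, the fundamental forms agree on $\Gamma$ by Proposition \ref{prop:bdry}, whence $\omega=\partial_\nu\omega=0$ on $\Gamma$. Thus $\omega$ is admissible. Finally, for $x\notin\overline O$, the right hand side of \eqref{eq:neumann} equals $e^{(n-2)\omega}F(x)$ applied to the left hand side. Since $(n-2)\omega=0$ on $\Gamma$ and $e_1(x)$ is onto, $F(x)=\id$. So $G=\id$ on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Theorem \ref{thm:main} gives $\Psi:M\to M$ with $\Psi^*g=e^{2\omega}g$ and $\Psi|_\Gamma=\id$. We show that $\Psi=\id$, which forces $\omega=0$; this rigidity is well known, cf.\ \cite{Lio97}. Along $\Gamma$ we have $\omega=0$, $d\Psi=\id$ and $(n-2)\partial_\nu\omega=0$.

Let $x\in M$ be a fixed point of $\Psi$. Extend $g$ past the boundary, and apply Lemma \ref{lem:jets} on a small ball about $x$. This gives real local solutions $v_0,\dots,v_n$ of $(-\Delta_g+c_n\mathrm{Scal}_g)v=0$ such that $v_0\neq0$ and the $v_i/v_0$, $i\geq1$, are coordinates near $x$. The functions $v_i':=e^{\frac{n-2}2\omega}v_i\circ\Psi$ solve the same equation. If $v_i'=v_i$ near $x$ for all $i$, then $\Psi=\id$ near $x$.

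By UCP, this is the case when $x\in\Gamma$, because the Cauchy data agree. It is also the case when $x$ lies in the closure of the set of points near which $\Psi=\id$. That set is thus non-empty, open and closed, so it is all of $M$.

If both connections are unitary, then $G^*G$ is parallel and equals $\id$ on $\Gamma$. Hence $G$ is unitary.
\end{proof}

\end{document}
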